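# A short proof of the Rohde–Schramm derivative estimate, and of the existence of the SLE trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a half-page proof of the sharp tail estimate for the derivative of the inverse SLE$_\kappa$ map, the main theorem of Berestycki and Jackson. The logarithm of the derivative is dominated by one martingale whose quadratic variation has a deterministic bound, and the exponent $4/\kappa+\kappa/16+1$ is the resulting Gaussian exponent. The same computation for the forward flow, integrated over area, gives the existence of the trace for $\kappa\ne8$ with no discretisation. A further elementary argument covers $\kappa=8$.

## 1. Introduction

Let $\kappa>0$ and $\xi_t=\sqrt\kappa B_t$, where $B$ is a standard Brownian motion. For $z$ in the upper half-plane $\mathbb H$, solve
$$\partial_tg_t(z)=\frac{2}{g_t(z)-\xi_t},\qquad g_0(z)=z,$$
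up to its lifetime $\zeta(z)$. Then $g_t$ maps $H_t=\{z\in\mathbb H:\zeta(z)>t\}$ conformally onto $\mathbb H$, and $\hat f_t(w)=g_t^{-1}(w+\xi_t)$ is jointly continuous in $(t,w)$. Put
$$q=\frac4\kappa+\frac\kappa{16}+1=\frac{(2+\kappa/4)^2}{\kappa}.$$

**Theorem 1.** *For all $\kappa,y>0$ and $t,p\ge0$,*
$$\mathbb E\,|\hat f_t'(iy)|^p\le\big(1+4t/y^2\big)^{p^2/(8q)}.\tag{1}$$
*Consequently, for every $\delta>0$, with $\varepsilon=\delta/(2q)$,*
$$\mathbb P\big[\,|\hat f_t'(iy)|>y^{-(1-\varepsilon)}\big]\le5^{q/2}\,y^{q-\delta}\qquad\text{for all }t\in[0,1],\ y\in(0,1).\tag{2}$$

Estimate (2) is the main theorem of [BJ] (Theorem 1.4 there), with explicit constants and without the restriction $\kappa\neq8$. Its standard application is the case $\kappa\ne8$ of the next theorem.

**Theorem 2.** *For every $\kappa>0$, almost surely, $\hat f_t(iy)$ converges as $y\downarrow0$, uniformly for $t$ in bounded intervals. Hence $(y,t)\mapsto\hat f_t(iy)$ extends continuously to $[0,\infty)^2$.*

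A deterministic result [RS, Theorem 4.1] states that if $\gamma(t)=\lim_{y\downarrow0}\hat f_t(iy)$ exists for all $t$ and is continuous, then $H_t$ is the unbounded component of $\mathbb H\setminus\gamma[0,t]$. So Theorem 2 says that SLE$_\kappa$ is generated by a curve. Our proofs do not use that result, or any other theorem about SLE.

### Previous proofs

Estimate (2) is due to Rohde and Schramm [RS, Corollary 3.5]; for the sharpness of $q$ see [JVL]. They change time, guess a family of solutions of a PDE, and sum over scales to return to a fixed time.

The simplest earlier proofs that we know streamline this method; see [L], [K] and [MSY]. Let $h$ be the reverse flow, $Z=h(iy)$ and $Y=\operatorname{Im}Z$. One computes the drift of $|h'|^aY^b(|Z|/Y)^r$, finds the exponents that make it a martingale or supermartingale, and optimises over them. One then removes the factor $Y^b$, whose exponent in the optimal martingale changes sign at $\kappa=8$.

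Berestycki and Jackson [BJ] instead use Sheffield's coupling [S] of reverse SLE with the Neumann Gaussian free field. Friz and Shekhar [FS] give an exponential martingale argument, which requires $\kappa<2$ and does not reach the exponent $q$.

For $\kappa\ne8$, Theorem 2 is [RS, Theorem 3.6]. It is deduced there from (2) using dyadic boxes, Koebe distortion and Borel–Cantelli. The later proofs in [MSY] and [Y] run the forward flow from a grid of points at each scale and again use Koebe's theorems.

For $\kappa=8$, Theorem 2 is due to Lawler, Schramm and Werner [LSW], through the scaling limit of the uniform spanning tree. Ambrosio and Miller [AM] gave a second proof using flow lines of the free field. A direct analytic proof is asked for in [RS, §1].

### What is new

The contribution is in the proofs.

- **Section 2 is the complete proof of Theorem 1.** It applies Itô's formula once, to $\log Z$. It needs no free field, time change, ansatz, optimisation or case distinction.
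- Section 3 proves Theorem 2 for $\kappa\neq8$. One area integral replaces the grids, the distortion theorems and Borel–Cantelli.
- Section 4 treats $\kappa=8$, which lies outside the scope of [BJ]. To our knowledge it is the first proof of this case directly from the Loewner equation.

The logarithmic martingales that we use are known: they underlie the couplings in [S]. The reverse one also appears in [FS] and [MSY], and the exponential that yields (1) can be recognised afterwards as a member of the supermartingale family in [MSY]. The simplification is to estimate *before* exponentiating, through the two pathwise inequalities in (5).

## 2. Proof of Theorem 1

Fix $t$ and $y$. For $0\le s\le t$ let
$$W_s=\xi_t-\xi_{t-s},\qquad h_s(w)=g_{t-s}(\hat f_t(w))-\xi_{t-s}.$$
Then $W$ has the law of $\sqrt\kappa B$ on $[0,t]$, and $h_t=\hat f_t$. Loewner's equation becomes
$$h_s(w)=w+W_s-\int_0^s\frac{2\,dr}{h_r(w)}.\tag{3}$$
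By uniqueness for this equation, $h$ is adapted to $W$. Write $Z_s=h_s(iy)$ and $Y_s=\operatorname{Im}Z_s$. Differentiating (3) in $w$, and separately taking its imaginary part, gives
$$\partial_s\log|h_s'(iy)|=\operatorname{Re}\frac2{Z_s^2}\le\frac2{|Z_s|^2}=\partial_s\log Y_s.$$
In particular $\partial_s(Y_s^2)\le4$. Integrating,
$$|\hat f_t'(iy)|\le Y_t/y\le|Z_t|/y,\qquad Y_t^2\le y^2+4t.\tag{4}$$

By Itô's formula, $d\log Z_s=Z_s^{-1}dW_s-(2+\kappa/2)Z_s^{-2}\,ds$. Taking real parts,
$$N_s:=\int_0^s\operatorname{Re}\frac1{Z_r}\,dW_r=\log\frac{|Z_s|}y+\Big(1+\frac\kappa4\Big)\log|h_s'(iy)|.$$
Also $\langle N\rangle_t\le\kappa\int_0^t|Z_s|^{-2}ds=\frac\kappa2\log(Y_t/y)$. So (4) gives
$$N_t\ge\Big(2+\frac\kappa4\Big)\log|\hat f_t'(iy)|,\qquad\langle N\rangle_t\le\frac\kappa4\log\Big(1+\frac{4t}{y^2}\Big).\tag{5}$$

Let $\lambda=p/(2+\kappa/4)$, so that $\kappa\lambda^2=p^2/q$. By (5),
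$$|\hat f_t'(iy)|^p\le e^{\lambda N_t}\le e^{\lambda N_t-\lambda^2\langle N\rangle_t/2}\,\big(1+4t/y^2\big)^{p^2/(8q)}.$$
The process $e^{\lambda N-\lambda^2\langle N\rangle/2}$ is a positive local martingale started at $1$, so its mean is at most $1$. This proves (1).

For $t,y\le1$, the case $p=2q$ gives $\mathbb E|\hat f_t'(iy)|^{2q}\le5^{q/2}y^{-q}$. By Markov's inequality, the probability in (2) is at most $5^{q/2}y^{2q(1-\varepsilon)-q}=5^{q/2}y^{q-\delta}$. ∎

## 3. The trace for $\kappa\ne8$

### The forward martingale

From now on, for $z\in\mathbb H$ and $t<\zeta(z)$, write $Z_t=g_t(z)-\xi_t$ and $Y_t=\operatorname{Im}Z_t$. Thus $z=\hat f_t(Z_t)$, and
$$dZ_t=\frac{2\,dt}{Z_t}-d\xi_t,\qquad\partial_t\log Y_t=-\frac2{|Z_t|^2},\qquad\partial_t\log|g_t'(z)|=-\operatorname{Re}\frac2{Z_t^2}.\tag{6}$$
Itô's formula now reads $d\log Z_t=-Z_t^{-1}d\xi_t+(2-\kappa/2)Z_t^{-2}dt$. As in Section 2,
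$$N_t(z):=\int_0^t\operatorname{Re}\frac1{Z_s}\,d\xi_s=\log\Big|\frac z{Z_t}\Big|-\Big(1-\frac\kappa4\Big)\log|g_t'(z)|,\qquad\langle N(z)\rangle_t\le\frac\kappa2\log\frac{Y_0}{Y_t}.\tag{7}$$
This is a local martingale on $[0,\zeta(z))$, localised by the times $n\wedge\inf\{t:Y_t\le1/n\}$.

For any continuous local martingale $M$ started at $0$, possibly on such a random interval, we have
$$\mathbb E\,S[M]\le2,\qquad\text{where }S[M]:=\sup_te^{M_t-\langle M\rangle_t}.\tag{8}$$
Indeed, $e^{2M-2\langle M\rangle}$ is a positive local martingale started at $1$. The maximal inequality gives $\mathbb P[S[M]>x]\le x^{-2}$, and (8) follows.

The suprema over time that we integrate below can be taken over rational times. They are therefore jointly measurable in the starting points and the path $\xi$.

### Two deterministic facts

If $s\le t<\zeta(z)$ and $|Z_t|\le r$, then
$$|Z_s|\le r+\frac{2(t-s)}r+\max_{[s,t]}|\xi-\xi_s|.\tag{9}$$
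To see this, integrate $dZ$ from $s$ to the first time in $[s,t]$ at which $|Z|\le r$.

Fix $T>0$; it suffices to prove Theorem 2 for $t\le T$. For $w\in\mathbb H$ let $D_w$ be the open disc with centre $w$ and radius $\frac12\operatorname{Im}w$. By (9) with $s=0$ and $r=2$,
$$\hat f_t(D_w)\subset\Omega:=\Big\{z\in\mathbb H:|z|\le2+T+\max_{[0,T]}|\xi|\Big\}\qquad(t\le T,\ |w|\le1).$$

Put $U_t(w)=\operatorname{Im}w\cdot|\hat f_t'(w)|$, and let $dA$ denote area. For $|a|\le1$, a change of variables and the subharmonicity of $|\hat f_t'|^{2+a}$ give
$$\int_{\hat f_t(D_w)}|g_t'|^{-a}\,dA=\int_{D_w}|\hat f_t'|^{2+a}\,dA\ge\frac\pi4(\operatorname{Im}w)^{-a}\,U_t(w)^{2+a}.\tag{10}$$

Below, the constants implicit in $\lesssim$ and $\gtrsim$ may depend on $\kappa$, $T$ and the path $\xi$, but not on $t\le T$ or on the points involved.

### Proof of Theorem 2 for $\kappa\neq8$

Choose $\lambda$ with the sign of $8-\kappa$, so close to $0$ that $\lambda$ and $a:=\lambda(1-\kappa/4)$ lie in $[-1,1]$ and
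$$\alpha:=\lambda(2-\kappa/4)-\kappa\lambda^2/2>0.$$
By (8) and Tonelli's theorem, almost surely $\Phi(z)=|z|^{-\lambda}S[\lambda N(z)]$ is integrable over every bounded subset of $\mathbb H$, and so over $\Omega$.

Let $t\le T$, $y\le1$ and $z\in\hat f_t(D_{iy})$. Then $|Z_t|$ and $Y_t$ lie in $[y/2,3y/2]$, and $Y_0\lesssim1$. By (7),
$$\Phi(z)\ge|Z_t|^{-\lambda}\,|g_t'(z)|^{-a}\,(Y_t/Y_0)^{\kappa\lambda^2/2}\gtrsim y^{a-\alpha}|g_t'(z)|^{-a}.$$
Integrating over $\hat f_t(D_{iy})$ and using (10),
$$y^{-\alpha}U_t(iy)^{2+a}\lesssim\int_\Omega\Phi\,dA<\infty.$$
Thus, almost surely, $|\hat f_t'(iy)|\lesssim y^{\alpha/(2+a)-1}$ for all $t\le T$ and $y\le1$. This bound is integrable at $y=0$, so $\hat f_t(iy)$ converges uniformly in $t\le T$. ∎

## 4. The trace for $\kappa=8$

Nothing above depends on this section. Let $\kappa=8$, so that $N_t(z)=\log|z\,g_t'(z)/Z_t|$. Define
$$\rho(r)=\sup_{t\le T,\ |w|\le r}U_t(w),\qquad\sigma(r)=\sup_{t\le T,\ s\le r}\ \int_0^\pi s\,|\hat f_t'(se^{i\theta})|\,d\theta.$$
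The last integral is the length of the image of a semicircle. We show that $\rho$ and $\sigma$ tend to $0$, and then use Theorem 1 to control the image of the imaginary axis.

**Lemma 3.** *Almost surely, $\rho(r)\to0$ as $r\downarrow0$.*

*Proof.* Fix $z$ and let $\Upsilon_t=Y_t/|g_t'(z)|$, which is nonincreasing by (6). We first reprove a fact from [RS, §6]: almost surely, if $Y_t\to0$ as $t\uparrow\zeta(z)$, then $\Upsilon_t\to0$.

Write $N=N(z)$. Since $2(\operatorname{Re}Z^{-1})^2=|Z|^{-2}+\operatorname{Re}Z^{-2}$, (6) and (7) give
$$N_t\le\log\frac{|z|}{\Upsilon_t},\qquad\langle N\rangle_t=2\log\frac{Y_0\Upsilon_t}{Y_t^2}.$$
So if $Y_t\to0$ and $\inf\Upsilon>0$, then for some positive integer $m$ the event $E_m=\{\sup N<m,\ \langle N\rangle\to\infty\}$ occurs. For $\lambda>0$, stop $e^{\lambda N-\lambda^2\langle N\rangle/2}$ when $N$ hits $m$. The stopped process is bounded by $e^{\lambda m}$, so its limit has mean $1$. This limit vanishes on $E_m$, whence $1\le e^{\lambda m}(1-\mathbb P[E_m])$. Letting $\lambda\downarrow0$ gives $\mathbb P[E_m]=0$, which proves the fact.

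It follows that for each $z$, almost surely,
$$F_r(z):=\sup_{t<\zeta(z)}\Upsilon_t\,\mathbf 1\{Y_t<2r\}\longrightarrow0\qquad(r\downarrow0).$$
Since $F_r(z)\le\operatorname{Im}z$, Fubini's theorem and dominated convergence give $\int_\Omega F_r\,dA\to0$ almost surely.

If $t\le T$ and $|w|\le r\le1$, then $F_r\ge\frac12\operatorname{Im}w\cdot|g_t'|^{-1}$ on $\hat f_t(D_w)$. By (10) with $a=1$, we get $\frac\pi8\rho(r)^3\le\int_\Omega F_r\,dA$. ∎

**Lemma 4.** *Almost surely, $\sigma(r)\to0$ as $r\downarrow0$.*

*Proof.* Take two starting points $z_1,z_2$, and write $Z_j,Y_j$ for their flows at a time $t<\zeta(z_1)\wedge\zeta(z_2)$. Let $M=N(z_2)-N(z_1)$. By (6), $\partial_t(Z_1-\bar Z_2)=-2(Z_1-\bar Z_2)/(Z_1\bar Z_2)$, and so
$$\partial_t\log Q_t=2\Big|\frac1{Z_1}-\frac1{Z_2}\Big|^2,\qquad\text{where }Q_t:=\frac{|Z_1-\bar Z_2|^2}{4Y_1Y_2}\ge1.$$
Therefore $\langle M\rangle_t\le8\int_0^t|1/Z_1-1/Z_2|^2\le4\log Q_t$. By (8) and Tonelli's theorem, the function
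$$\Psi(z_1,z_2)=|z_1/z_2|^{1/8}\,S[M/8]$$
is almost surely integrable over $\Omega\times\Omega$.

Let $t\le T$, $s\le r\le1$ and $0<\theta_1\le\theta_2\le\pi/2$. Put $w_j=se^{i\theta_j}$ and $v_j=\operatorname{Im}w_j$. Note that $|w_1-\bar w_2|=2s\sin\frac{\theta_1+\theta_2}2\le2v_2$. For $z_j\in\hat f_t(D_{w_j})$ we have $Z_j\in D_{w_j}$, so
$$|Z_1/Z_2|\ge\tfrac13,\qquad|Z_1-\bar Z_2|\le3v_2,\qquad Q_t\le9v_2/v_1.$$
Hence
$$\Psi(z_1,z_2)\ge\Big|\frac{Z_1\,g_t'(z_2)}{Z_2\,g_t'(z_1)}\Big|^{1/8}Q_t^{-1/16}\gtrsim\Big(\frac{v_1}{v_2}\Big)^{1/16}|g_t'(z_1)|^{-1/8}\,|g_t'(z_2)|^{1/8}.$$
Integrate in both variables, using (10) with $a=1/8$ and $a=-1/8$. This gives
$$(v_2/v_1)^{1/16}\,U_t(w_1)^{17/8}\,U_t(w_2)^{15/8}\lesssim1.$$

So there is an almost surely finite $K$, not depending on $t,s,\theta_1,\theta_2$, with the following property. Whenever $U_t(w_1)$ and $U_t(w_2)$ both exceed some $x>0$,
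$$\int_{\theta_1}^{\theta_2}\frac{d\theta}{\sin\theta}=\log\frac{\tan(\theta_2/2)}{\tan(\theta_1/2)}\le\log\frac{2v_2}{v_1}\le\log\frac K{x^{64}}.$$
The set $\{\theta\in(0,\pi/2]:U_t(se^{i\theta})>x\}$ therefore has measure at most $\log^+(K/x^{64})$ with respect to $d\theta/\sin\theta$. It is empty for $x\ge\rho(r)$. Integrating over $x$,
$$\int_0^{\pi/2}s\,|\hat f_t'(se^{i\theta})|\,d\theta=\int_0^{\pi/2}U_t(se^{i\theta})\frac{d\theta}{\sin\theta}\le\int_0^{\rho(r)}\log^+\frac K{x^{64}}\,dx.$$
The same argument with $w_j=se^{i(\pi-\theta_j)}$ bounds the other quarter circle. By Lemma 3 the bound tends to $0$ with $r$. ∎

### Proof of Theorem 2 for $\kappa=8$

We must show that
$$\Delta:=\lim_{\eta\downarrow0}\ \sup\big\{|\hat f_t(iy)-\hat f_t(iy')|:t\le T,\ 0<y,y'\le\eta\big\}$$
vanishes almost surely. Below, $C$ denotes deterministic constants depending only on $T$.

Let $\ell_t(r)=\int_0^r|\hat f_t'(iy)|\,dy$. Since $q=2$, (1) gives $\mathbb E|\hat f_t'(iy)|^4\le1+4t/y^2$. By Minkowski's inequality,
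$$\mathbb E\,\ell_t(r)^4\le C(r^2+r^4)\qquad(t\le T,\ r>0).\tag{11}$$

Fix $\delta\in(0,1)$. For $n\ge1$ put $\eta=\sqrt{T/n}$ and $t_k=k\eta^2$, and for $0\le k<n$ put
$$r_k=3\eta+\max_{[t_k,t_{k+1}]}|\xi-\xi_{t_k}|.$$
Let $R_n=\max_kr_k$ and $L_n=\max_k\ell_{t_k}(\delta r_k)$. Since $\xi$ is continuous, $R_n\to0$. Each $r_k$ is independent of $\hat f_{t_k}$, and $\mathbb E[r_k^2+r_k^4]\le C/n$ by Brownian scaling. So (11) gives
$$\mathbb E\,L_n^4\le\sum_{k<n}\mathbb E\,\ell_{t_k}(\delta r_k)^4\le C\delta^2.$$

Let $t\in[t_k,t_{k+1}]$ and $y\le\eta$. By (9) with $r=\eta$, we have $\hat f_t(iy)=\hat f_{t_k}(w)$ for some $w\in\mathbb H$ with $|w|\le r_k$. Join $w$ to $i|w|$ by a circular arc, and then to $ir_k$ along the imaginary axis. This gives
$$|\hat f_t(iy)-\hat f_{t_k}(ir_k)|\le\sigma(R_n)+\ell_{t_k}(r_k)\le\sigma(R_n)+\rho(R_n)\log\frac1\delta+L_n,$$
where the last step uses $|\hat f_{t_k}'(iv)|\le\rho(R_n)/v$ for $\delta r_k\le v\le r_k$.

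Lemmas 3 and 4 now give $\Delta\le2\liminf_nL_n$ almost surely. By Fatou's lemma, $\mathbb E\Delta^4\le C\delta^2$. Since $\delta$ is arbitrary, $\Delta=0$ almost surely. ∎
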